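# Nonresonance and global existence of anisotropic nonlinear waves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The subject of this article is the small data Cauchy problem for systems of quasilinear wave equations in three space dimensions in which each component has its own light cone. The cones need not be round. They may be nested, they may cross, and they may touch. The nonlinearity is quadratic, which is the critical order in this dimension, so some cancellation is needed: already $\Box u=(\partial_tu)^2$ has small solutions which break down [6]. We identify the resonant interactions of such a system. We then prove that if these interactions cancel, small solutions are global and decay like free waves.

For a single cone, the required cancellation is the null condition of Klainerman [8] and Christodoulou [4]. For round concentric cones it need only be imposed among waves of equal speed. This was shown by Yokoyama [18], Sideris and Tu [15], and Sogge [16], and for isotropic elasticity by Sideris [14] and Agemi [1]. All of these proofs use rotations which preserve every cone at once.

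What happens without this symmetry is a question going back to John and Klainerman; see the account in [17]. Liess [11] treated crystal optics with nonlinearities vanishing to high order. Anderson [2] proved global stability for an anisotropic cubic system in two dimensions. X. Wang [17] obtained global solutions for a three-dimensional system whose speeds agree in one direction, as in a uniaxial crystal. Klainerman and Wang [10] derived decay from the scaling operator alone and applied it to cubic semilinear systems. To our knowledge, the quadratic quasilinear problem in three dimensions has remained open for general cones, even nested ones. Theorem 1.1 solves it for an arbitrary configuration of cones about a common time axis.

The plan of the proof comes from Sideris [14], which builds on [9]. There the scaling operator compensates for the missing Lorentz invariance by confining each wave family to its own cone. Distinct families then barely overlap, and only the leading interaction of a family with itself has to cancel. Crossing cones do overlap, and there are no rotations to supply decay. We therefore run this argument one frequency at a time. The scaling operator confines the interactions which produce a frequency $\xi$ to the hyperplane $\xi\cdot X=0$. On that hyperplane, each family concentrates along the section of its cone. If two sections differ, a power of $t$ is gained. If they coincide, the null condition gains one instead. The result is a uniform bound for the Fourier transform of the source near the characteristic cone, and this bound takes the place of the rotations in the decay estimate.

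Other borrowed ideas should be mentioned. The link between plane waves and the null condition is explained in [7]. The first two conditions of Definition 1.1 describe the space-time resonances of Germain, Masmoudi, and Shatah [5], [13]. The scaling operator was used for anisotropic systems in [2] and [10], and our Proposition 3.1 is close in spirit to [10].

After stating the theorem, we examine the hypotheses in Section 2. The proof occupies Section 3 and consists of four propositions: a pointwise estimate, a null form estimate on hyperplanes, a Fourier bound for the source, and an energy estimate.

1.1. *Notation.* Points of space-time are written $X=(t,x)$ and covectors $\xi=(\xi_0,\xi')$. The hyperplane $\xi\cdot X=0$ is denoted by $\xi^\perp$. We write $\mathbf i=\sqrt{-1}$ and $\langle r\rangle=(1+|r|^2)^{1/2}$. A hat denotes the Fourier transform in all variables, and $m(D)$ is a Fourier multiplier in $x$. Factors of $2\pi$ are suppressed. Set
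$$\partial=(\partial_t,\nabla),\qquad S=t\partial_t+x\cdot\nabla,\qquad \Gamma=(\nabla,S),\qquad \Theta=\xi\cdot\partial_\xi ,$$
so that $\widehat{Sf}=-(\Theta+4)\hat f$. By $\Gamma^{\le l}f$ we mean the collection of all products of at most $l$ of the fields $\Gamma$, applied to $f$. We fix an even function $\phi\in C_0^\infty(-1,1)$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]$.

1.2. *The equations.* Let $p_1,\dots,p_n$ be real quadratic forms on $\mathbb R^4$, with polarizations $p_j(\xi,\eta)$, and put $\Box_j=p_j(\partial)$. We assume that

(H) $\qquad p_j(\xi)=\xi_0^2$ when $\xi'=0$, and $p_j(\xi)<0$ when $\xi_0=0$, $\xi'\ne0$.

Thus, for each $\Box_j$, the time axis is timelike and the initial plane is spacelike. No relation between the forms is assumed. If $\eta\ne0$ and $p_j(\eta)=0$, the *ray* of $\eta$ is the line in space-time spanned by $dp_j(\eta)$. The union of these rays is the light cone $\mathcal C_j$.

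The system for $u:\mathbb R^{1+3}\to\mathbb R^n$ is
$$\Box_iu^i=\sum_{j,\mu,\nu}g^{\mu\nu}_{ij}(\partial u)\,\partial_\mu\partial_\nu u^j+f_i(\partial u),\qquad i=1,\dots,n.\tag{1.1a}$$
The coefficients are real and smooth near the origin, and
$$g^{\mu\nu}_{ij}=g^{\nu\mu}_{ij}=g^{\mu\nu}_{ji},\qquad g(0)=0,\qquad f=O(|\partial u|^2).\tag{1.1b}$$
Write the quadratic part of the right-hand side as $N^i(u,u)$, with $N$ symmetric and bilinear. If $\mathbf e_j$ is the standard basis of $\mathbb R^n$, the symbol of $N$ is defined by
$$N^i\big(e^{\mathbf i\eta\cdot X}\mathbf e_j,\;e^{\mathbf i\zeta\cdot X}\mathbf e_k\big)=N^i_{jk}(\eta,\zeta)\,e^{\mathbf i(\eta+\zeta)\cdot X}.$$

1.3. *The global existence theorem.*

*Definition* 1.1. Nonzero covectors $\eta$, $\zeta$, and $\xi=\eta+\zeta$ form a *resonance of type* $(i,j,k)$ if

- (R1) $p_i(\xi)=p_j(\eta)=p_k(\zeta)=0$;
- (R2) $dp_j(\eta)$ and $dp_k(\zeta)$ are parallel;
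- (R3) $\xi^\perp\cap\mathcal C_j=\xi^\perp\cap\mathcal C_k$.

The null condition is

(N) $\qquad N^i_{jk}(\eta,\zeta)=0$ at every resonance of type $(i,j,k)$.

Section 2.3 shows that resonances are rare. For round concentric cones, (N) is the usual null condition. For two cones which cross without tangency, it places no restriction on the products of one family with the other.

THEOREM 1.1. *Assume* (H), (1.1b), *and* (N). *There exist $\gamma>0$ and an integer $\kappa$ with the following property. For each $R_0>0$ there are constants $\varepsilon_0>0$ and $C$ such that, if the initial data are smooth, are supported in $|x|\le R_0$, and satisfy*
$$\|u(0)\|_{H^{\kappa+1}}+\|\partial_tu(0)\|_{H^\kappa}\le\varepsilon\le\varepsilon_0,$$
*then* (1.1a) *has a unique global smooth solution. For $t\ge0$ it satisfies*
$$\|\partial u(t)\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-1},\qquad \|\partial u(t)\|_{H^\kappa}\le C\varepsilon\langle t\rangle^{1/100}.$$
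*Moreover, there is a finite energy solution $u_+$ of the equations $\Box_iu_+^i=0$ such that*
$$\|\partial u(t)-\partial u_+(t)\|_{L^2}\le C\varepsilon\langle t\rangle^{-\gamma/2}.$$

## 2. Preliminaries

2.1. *The linear operator.* By (H), there are vectors $d_j$ and positive symmetric matrices $B_j$ such that
$$p_j(\xi)=(\xi_0-d_j\cdot\xi')^2-|B_j\xi'|^2.$$
A *mode* is a pair $a=(j,\pm)$. We put
$$\lambda_a(\xi')=d_j\cdot\xi'\pm|B_j\xi'|,\qquad \sigma_a(\xi)=\xi_0-\lambda_a(\xi'),\qquad \xi^a=(\lambda_a(\xi'),\xi').$$
Thus $p_j=\sigma_{(j,+)}\sigma_{(j,-)}$.

Suppose that $\Box_jv^j=G^j$ for all $j$, and that $v=0$ for $t\le0$. Write $G^a=G^j$ when $a=(j,\pm)$. Duhamel's formula gives $\partial v=\mathcal KG$, where
$$\mathcal KG(t)=\sum_a\int_0^\infty e^{\mathbf ir\lambda_a(D)}\Pi_a(D)G^a(t-r)\,dr,\qquad \Pi_a(\xi')=\pm\frac{\xi^a\otimes\mathbf e_j}{2|B_j\xi'|}.\tag{2.1a}$$
The symbols $\Pi_a$ are smooth and homogeneous of degree zero. At times after the support of $G$, this becomes the free wave
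$$\mathcal KG(X)=\sum_a\int e^{\mathbf i\xi^a\cdot X}\,\Pi_a(\xi')\,\hat G^a(\xi^a)\,d\xi'.\tag{2.1b}$$
The commutation rules are
$$\nabla\mathcal K=\mathcal K\nabla,\qquad S\mathcal K=\mathcal K(S+1).\tag{2.1c}$$

For a unit vector $e\in\mathbb R^4$, the derivative of $\sigma_a$ in the direction $e$ is
$$\rho_a(\eta')=e_0-e'\cdot\nabla\lambda_a(\eta').$$
It is homogeneous of degree zero. It measures the speed at which the ray of $\eta^a$ crosses the hyperplane $e^\perp$.

LEMMA 2.1. *Uniformly in $e$ and in $h,\ell>0$,*
$$\operatorname{meas}\{\xi:\ 1\le|\xi|\le2,\ |\sigma_a(\xi)|\le h,\ |e\cdot\xi|\le\ell\}\le Ch\ell,\tag{2.2a}$$
$$\operatorname{meas}\{\omega\in S^2:\ |\rho_a(\omega)|\le\ell\}\le C\ell.\tag{2.2b}$$
*Suppose that $|e'|$ is bounded below, and let $J$ be a measurable subset of the unit circle orthogonal to $e'$. If $\omega$ is restricted to those vectors whose projection along $e'$ has its direction in $J$, the bound in* (2.2b) *improves to $C|J|\ell$.*

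*Proof.* We use Archimedes' theorem: about any axis, area on $S^2$ is the product of length in the height and length in the angle.

For (2.2a), change variables linearly so that $\lambda_a=\pm|\xi'|$. The bound is trivial unless $h$ and $\ell$ are both small. In that case $|\xi_0|$ is bounded below on the set, so the set is empty unless $|e'|$ is bounded below. For fixed $\xi_0$ and $|\xi'|$, the admissible directions then have area $O(\ell)$. The pair $(\xi_0,|\xi'|)$ ranges over a set of area $O(h)$.

For (2.2b), note that $|\rho_a|\ge\frac12$ if $|e'|$ is small. Otherwise write
$$\rho_a(\omega)=e_0-d_j\cdot e'\mp B_je'\cdot\tilde\omega,\qquad \tilde\omega=B_j\omega/|B_j\omega|.$$
The map $\omega\mapsto\tilde\omega$ is a diffeomorphism of $S^2$. The angle of $\tilde\omega$ about $B_je'$ is a bi-Lipschitz function of the angle of $\omega$ about $e'$. Both remaining claims follow. □

2.2. *The nonlinearity.* In $N$, replace each $\partial_t^2u^j$ by $\partial_t^2u^j-\Box_ju^j$. This changes $N^i_{jk}(\eta,\zeta)$ by multiples of $p_j(\eta)$ and $p_k(\zeta)$, so it does not affect (N). From now on $N$ denotes the modified form. It involves only $U=\partial u$ and $\nabla U$, and we also write it as $N(U,U)$.

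The section of $\mathcal C_j$ by $\xi^\perp$ is described by the quadratic form
$$\Delta_j(\eta)=p_j(\xi,\eta)^2-p_j(\xi)p_j(\eta).\tag{2.3}$$
This is a quarter of the discriminant of the polynomial $r\mapsto p_j(\eta+r\xi)$. It depends only on $\eta$ modulo $\xi$, and its $\eta_0^2$ coefficient is $|B_j\xi'|^2$.

Fix $j,k$, and let $\mathcal P_\xi(\eta')$ be the resultant of $\Delta_j$ and $\Delta_k$ as quadratics in $\eta_0$. It is a quartic form in $\eta'$, unchanged when a multiple of $\xi'$ is added to $\eta'$. Its coefficients are homogeneous polynomials in $\xi$. Put
$$\|\mathcal P_\xi\|=\max_{|\eta'|\le1}|\mathcal P_\xi(\eta')|.$$

LEMMA 2.2. *Assume* (N). *There is a constant $c_1>0$ such that, whenever $\xi=\eta+\zeta$ and $\Lambda^{-1}\le|\xi|,|\eta|,|\zeta|\le\Lambda$,*
$$|N^i_{jk}(\eta,\zeta)|\le C\Lambda^9\Big[|p_i(\xi)|+|p_j(\eta)|+|p_k(\zeta)|+|p_j(\xi,\eta)|+\|\mathcal P_\xi\|\Big]^{c_1}.\tag{2.4}$$

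*Proof.* We first show that nonzero covectors for which the bracket vanishes form a resonance. Condition (R1) is clear, and it implies $\xi'\ne0$. Hence $\Delta_j$ and $\Delta_k$ have nonzero constant leading coefficients in $\eta_0$. Since their resultant vanishes, they have a common factor.

If $p_j(\xi)=0$, then $\Delta_j$ is the square of a linear form. Otherwise it has rank three and is irreducible. The same is true of $\Delta_k$. In all cases we conclude that $\Delta_k=c\Delta_j$ for some $c\ne0$.

Suppose that the rank is one. Then $p_j(\xi)=p_k(\xi)=0$, and $dp_j(\xi)$ is parallel to $dp_k(\xi)$. Their common line is the section of either cone by $\xi^\perp$, which gives (R3). Orthogonal null covectors are parallel, so $\eta$, and hence $\zeta$, is a multiple of $\xi$. This gives (R2).

Suppose that the rank is three. Modulo $\xi$, each zero of $\Delta_j$ has a representative $\vartheta$ with $p_j(\xi,\vartheta)=p_j(\vartheta)=0$. At such a point,
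$$d\Delta_j(\vartheta)=-p_j(\xi)\,dp_j(\vartheta).\tag{2.5}$$
Therefore
$$\xi^\perp\cap\mathcal C_j=\{d\Delta_j(\vartheta):\Delta_j(\vartheta)=0\}.$$
The same holds for $k$, and (R3) follows. Next, $\Delta_k(\zeta)=\Delta_k(\eta)=c\Delta_j(\eta)=0$, so $p_k(\xi,\zeta)=0$. Since $d\Delta_k(\zeta)=-c\,d\Delta_j(\eta)$, formula (2.5) and its analogue for $k$ give (R2).

Resonances are invariant under dilation. So (N) holds separately for the homogeneous parts of $N^i_{jk}$, which have degrees two and three.

We now use Łojasiewicz's inequality [3, §2.6]: if $f$ and $g$ are real polynomials, and $f$ vanishes wherever $g$ does in a compact semialgebraic set, then $|f|\le C|g|^c$ on that set for some $c>0$. Take the set $|\eta|,|\zeta|\le1$. Let $f$ be $|\xi|^2|\eta|^2|\zeta|^2$ times the squared modulus of a homogeneous part of $N^i_{jk}$. Let $g$ be the sum of the squares of the first four terms in the bracket and of the coefficients of $\mathcal P_\xi$. Evaluating the inequality at $(\eta,\zeta)/\Lambda$ gives (2.4). □

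2.3. *What the condition requires.* This subsection is not needed for the proof.

LEMMA 2.3. *Every resonance of type $(i,j,k)$ is of one of the following two kinds.*

- *The covectors $\eta,\zeta,\xi$ are parallel. The cones $\mathcal C_j$ and $\mathcal C_k$ are tangent to $\xi^\perp$ along the same ray, and $p_i(\xi)=0$.*
- *The forms $p_i,p_j,p_k$ are distinct. The hyperplane $\xi^\perp$, which is tangent to $\mathcal C_i$, cuts $\mathcal C_j$ and $\mathcal C_k$ in the same two-dimensional cone.*

*Proof.* The common ray in (R2) is annihilated by $\eta$ and by $\zeta$. Hence it lies in $\xi^\perp$, and $p_j(\xi,\eta)=p_k(\xi,\zeta)=0$. If $p_j(\xi)$ or $p_k(\xi)$ vanishes, the three covectors are parallel, and we have the first alternative.

Otherwise $p_i$ differs from $p_j$ and $p_k$. Also $p_j\ne p_k$, since equality and (R2) would make the covectors parallel. A hyperplane which contains a ray of a light cone, and is not tangent to it, cuts it in a two-dimensional cone. Now (R3) gives the second alternative. □

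If the distinct cones are strictly nested, resonances occur only when $p_i=p_j=p_k$. Then (N) is the classical null condition within each family, exactly as for round cones.

The second kind of resonance is absent when there are at most two cones, and also for generic forms. If in addition no two distinct cones are tangent, only the symbols $N^i_{jk}$ with $p_j=p_k$ are restricted. They must vanish on multiples of the covectors with $p_i(\xi)=p_j(\xi)=0$. For $p_i\ne p_j$, these are the phase matching directions of second harmonic generation.

As an example, let
$$p_1=\xi_0^2-|\xi'|^2,\qquad p_2=\xi_0^2-c_1^2\xi_1^2-c_2^2\xi_2^2-c_3^2\xi_3^2,$$
with positive speeds $c_l\ne1$. The cones are nowhere tangent, and they cross if $\min c_l<1<\max c_l$. Theorem 1.1 applies to
$$\begin{aligned}\Box_1u&=\partial_tv\,\partial_t^2u+\partial_tu\,\partial_tv+p_1(\partial v),\\ \Box_2v&=\partial_tu\,\partial_t^2v+\partial_tu\,\partial_tv+p_2(\partial u).\end{aligned}$$
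If instead $c_3=1$ and $c_1,c_2\ne1$, the cones touch. The mixed symbols $N^i_{12}$ are then restricted only on multiples of $(1,0,0,\pm1)$.

*Note.* We do not claim that (N) is necessary in every configuration.

## 3. Proof of the existence theorem

3.1. *Truncation and commutation.* In order to take Fourier transforms in time, we multiply the right-hand side of (1.1a) by $\phi_L=\phi(t/L)$, where $L\ge8$. The truncated system agrees with the original for $t\le L/2$ and is linear for $t\ge L$.

Write it as $h^{\mu\nu}\partial_\mu\partial_\nu u=\phi_Lf$, with summation over repeated indices. By (H) and (1.1b), for small $U=\partial u$ the equations
$$\begin{aligned}h^{00}\partial_tU_0+2h^{0l}\partial_lU_0+h^{lm}\partial_lU_m&=\phi_Lf,\\ -h^{lm}\partial_tU_m+h^{lm}\partial_mU_0&=0,\end{aligned}$$
with $l,m=1,2,3$, form a symmetric hyperbolic system. We use it in the form
$$\partial_tU+A^l(\phi_L,U)\partial_lU=Z(\phi_L,U),\tag{3.1}$$
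with symmetrizer $A^0(\phi_L,U)$. At $U=0$ the matrices do not depend on $\phi_L$, and $Z=O(|U|^2)$.

The standard local theory [12] provides existence, uniqueness, continuous dependence, and finite propagation speed. It also shows that a smooth solution continues as long as $U$ stays small in $W^{1,\infty}$. In particular, $u$ is supported in $|x|\le C\langle t\rangle$, and the norms used below are $O(\varepsilon)$ on $t\le4$.

Solving for $\partial_t^2u$, we can also write the truncated system as
$$\Box_iu^i=\phi_LN^i(U,U)+O\big(|U|^2(|U|+|\nabla U|)\big).\tag{3.2}$$
The right-hand side is a smooth function of $(\phi_L,U,\nabla U)$, affine in $\nabla U$, and it vanishes for $t\ge L$.

Let $\chi_0(t)=1-\phi(t/2)$ for $t\ge0$, and $\chi_0=0$ for $t<0$. Let $\chi(t)=\phi(t/2)-\phi(t)$. Define
$$F^i=\Box_i(\chi_0u^i),\qquad F_T=\chi(t/T)F,\qquad T=1,2,4,\dots.$$
Then $F_T$ is supported in $T/2\le t\le2T$, and $U=\sum_T\mathcal KF_T$ for $t\ge2$.

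A number $0<\gamma\le1/64$, depending only on the system, will be fixed in Section 3.4. Put $\delta=\gamma/30$, choose an integer $\kappa\ge13+3/\delta$, and put $\theta=1/(100\kappa)$. With the weight
$$W(\xi)=|\xi|^{-5/4}\langle\xi\rangle^{-10},$$
the quantities to be controlled are
$$\begin{aligned}\mathcal E&=\sup_{0\le t\le2L}\langle t\rangle^{-\theta}\|\Gamma^{\le\kappa}U(t)\|_{L^2},\\ \mathcal D&=\sup_{0\le t\le2L}\langle t\rangle\|\Gamma^{\le1}U(t)\|_{L^\infty},\\ \mathcal F&=\sup_{T,a}\ \sup_{|\sigma_a(\xi)|\le2T^{-1/8}}T^\gamma\,W(\xi)^{-1}|\hat F^a_T(\xi)|.\end{aligned}\tag{3.3}$$
Set
$$\mathcal M=\varepsilon+\mathcal E+\mathcal D+\mathcal F,\qquad \varepsilon_1=\varepsilon+\mathcal M^2.$$
Until the end of the proof, $u$ is a global smooth solution of the truncated system for which $\mathcal M$ is small. All constants are independent of $L$, $T$, and $\varepsilon$.

LEMMA 3.1. *The source satisfies*
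$$\|\Gamma^{\le\kappa-1}F_T\|_{L^1(\mathbb R^4)}\le C\varepsilon_1T^2,\tag{3.4a}$$
$$\|F(t)\|_{H^1}\le C\varepsilon_1\langle t\rangle^{-1+\theta},\qquad \|\Gamma^{\le1}F(t)\|_{W^{2,4}}\le C\varepsilon_1\langle t\rangle^{-3/2+\theta}.\tag{3.4b}$$
*Consequently, if $l\le\kappa-1$ and $|\sigma_a(\xi)|\le3$ for some $a$, then*
$$|\Theta^l\hat F_T(\xi)|\le C\varepsilon_1T^2\langle\xi\rangle^{-(\kappa-1-l)}.\tag{3.4c}$$

*Proof.* For $t\le2$ the local theory applies. For $t\ge2$, $F$ is the right-hand side of (3.2). Its derivatives in (3.4a) are bounded by sums of products of between $2$ and $\kappa+1$ factors $\Gamma^\alpha U$, of total order at most $\kappa$. Put the two highest factors in $L^2$, and the others in $L^\infty$ by Sobolev's inequality. This gives the bound $C\mathcal M^2t^{(\kappa+1)\theta}$ in $L^1_x$, and (3.4a) follows.

Let $Y=\Gamma^{\le1}U$. The components of $\Gamma^{\le1}F$ are sums of terms $\Phi$ and $\nabla\Phi$, where $\Phi$ is a smooth function of $(\phi_L,S\phi_L,Y)$ vanishing to second order at $Y=0$. The Moser and Gagliardo–Nirenberg inequalities give
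$$\|F\|_{H^1}\le C\|Y\|_\infty\|Y\|_{H^1},\qquad \|\Phi\|_{W^{3,4}}\le C\|Y\|_\infty^{3/2}\|Y\|_{H^6}^{1/2}.$$
This proves (3.4b). Finally, (3.4c) follows from (3.4a), because $\langle\xi\rangle\le C\langle\xi'\rangle$ in the stated region. □

3.2. *Pointwise estimates.* We begin by splitting the solution operator according to the size of $\sigma_a$. Given $T$, put
$$s=T^{-1/8}.$$
For $t\le4T$, the integral in (2.1a) is unchanged if we insert the kernel $K_T(r)=\mathbf 1_{r>0}\,\phi(r/8T)$ and integrate over all real $r$. Write $K_T=K^\flat+K^\sharp$, where $\hat K^\flat(\sigma)=\phi(\sigma/s)\hat K_T(\sigma)$. Since $\hat K_T(\sigma)=T\hat K_1(T\sigma)$ and $\hat K_1$ is a symbol of order $-1$, we have for every $l$
$$|(\sigma\partial_\sigma)^l\hat K^\flat(\sigma)|\le\frac{C_l\,\mathbf 1_{|\sigma|\le s}}{|\sigma|+1/T},\qquad |K^\sharp(r)|\le C_l\langle sr\rangle^{-l}.\tag{3.5a}$$
Correspondingly, $\mathcal K=\mathcal K^\flat+\mathcal K^\sharp$ for $t\le4T$, and
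$$\widehat{\mathcal K^\flat G}=\sum_a\hat K^\flat(\sigma_a)\,\Pi_a\hat G^a.\tag{3.5b}$$

PROPOSITION 3.1. *For all $T$ and all $t\ge2$,*
$$\|\Gamma^{\le1}\mathcal KF_T(t)\|_{L^\infty}\le C(\varepsilon_1+\mathcal F)\,T^{-\gamma/3}\,t^{-1}.\tag{3.6}$$
*In particular, $\mathcal D\le C(\varepsilon_1+\mathcal F)$.*

*Proof.* Suppose that $|\sigma_a(\xi)|\le2s$. The same is then true of $e^r\xi$ for $-1\le r\le0$. On this interval, the function $r\mapsto\hat F^a_T(e^r\xi)$ is bounded by $C\mathcal FT^{-\gamma}W(\xi)$. By (3.4c), its derivative of order $\kappa-13$ is bounded by $C\varepsilon_1T^2W(\xi)$. Interpolation gives
$$|\Theta^l\hat F_T^a(\xi)|\le C(\varepsilon_1+\mathcal F)T^{-\gamma/2}W(\xi),\qquad l\le3.$$
By (2.1c), we have to estimate $\mathcal KG$, where $G$ is $F_T$, $\nabla F_T$, or $(S+1)F_T$. For these sources, in the same region,
$$|\Theta^l\hat G^a(\xi)|\le C(\varepsilon_1+\mathcal F)T^{-\gamma/2}\langle\xi\rangle W(\xi),\qquad l\le2.\tag{3.7a}$$

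Since $\Theta(\xi\cdot X)=\xi\cdot X$, we have
$$e^{\mathbf i\xi\cdot X}=\langle\xi\cdot X\rangle^{-2}\big(1-\mathbf i(\xi\cdot X)\Theta\big)e^{\mathbf i\xi\cdot X}.$$
Two integrations by parts along the lines through the origin therefore yield
$$\Big|\int e^{\mathbf i\xi\cdot X}q(\xi)\,d\xi\Big|\le C\sum_{l\le2}\int\langle\xi\cdot X\rangle^{-2}|\Theta^lq(\xi)|\,d\xi.\tag{3.7b}$$
The same inequality holds for integrals over the cone $\sigma_a=0$ with the measure $d\xi'$.

By (2.2a) and scaling, the set where $M\le|\xi|\le2M$, $|\sigma_a|\le h$, and $|\xi\cdot X|\le\ell$ has measure at most $CM^2h\ell/|X|$. Summing over dyadic $M$ and dyadic $\ell\ge1$, we get
$$\int_{|\sigma_a|\le h}\langle\xi\cdot X\rangle^{-2}\langle\xi\rangle W(\xi)\,d\xi\le Ch/|X|.\tag{3.7c}$$

Suppose that $t\ge2T$. Divide (3.7c) by $h$ and let $h\to0$. This bounds the corresponding integral over the cone by $C/|X|$. Now (3.6) follows from (2.1b), (3.7a), and (3.7b).

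Suppose that $t\le2T$. Note that $\Theta\sigma_a=\sigma_a$ and $\Theta\Pi_a=0$. Using (3.5a), (3.5b), and (3.7a)–(3.7c), and summing over dyadic $h$ between $1/T$ and $1$, we find
$$|\mathcal K^\flat G|\le C(\varepsilon_1+\mathcal F)T^{-\gamma/2}\log(2T)\,t^{-1}.$$

For the other part, the symbol $e^{\mathbf ir\lambda_a}\Pi_a\langle\xi'\rangle^{-2}$ has norm $O(\langle r\rangle)$ in $H^1(\mathbb R^3)$. Because $\langle x\rangle^{-1}\in L^4$, its kernel has norm $O(\langle r\rangle)$ in $L^{4/3}$. Hence (3.4b) and (3.5a) give
$$|\mathcal K^\sharp G|\le Cs^{-2}\sup_t\|G(t)\|_{W^{2,4}}\le C\varepsilon_1T^{-6/5}.$$
This proves (3.6). The bound for $\mathcal D$ follows by summation over $T$. □

3.3. *Estimates on hyperplanes.* For a unit vector $e$ and a function $h$ on $\mathbb R^4$, define
$$h^e(\eta)=\int|h(\eta+re)|\,dr,\qquad \|h\|_e=\|h^e\|_{L^2(e^\perp)}.$$
By the theorems of Plancherel and Fubini, for every real $c$,
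$$\int_{e\cdot X=c}|v|^2\le C\|\hat v\|_e^2,\tag{3.8a}$$
and for nonnegative $h_1,h_2$,
$$\int(h_1*h_2)(re)\,dr=\int_{e^\perp}h_1^e(\eta)\,h_2^e(-\eta)\,d\eta\le\|h_1\|_e\|h_2\|_e.\tag{3.8b}$$

LEMMA 3.2. *Let $\Omega\subset S^2$ satisfy $\operatorname{meas}\{\omega\in\Omega:|\rho_a(\omega)|\le\ell\}\le A\ell$ for all $\ell>0$. Let $h=(|\sigma_a|+1/T)^{-1}$ on the set where $M\le|\eta|\le2M$ and $\eta'/|\eta'|\in\Omega$, and let $h=0$ elsewhere. Then*
$$\|h\|_e\le CA^{1/2}M^{3/2}\log^2(2+MT).$$

*Proof.* By scaling we may take $M=1$, with $T$ replaced by $MT$, which is now any positive number. For any set $\mathcal A$, the quantity $\|\mathbf 1_{\mathcal A}\|_e^2$ is at most the measure of $\mathcal A$ times the largest measure of its sections by lines parallel to $e$.

Consider the part of the support where $|\sigma_a|\le d$ and $\ell\le|\rho_a|\le2\ell$. It has measure at most $CAd\ell$. Along each line parallel to $e$, the function $\sigma_a$ is convex or concave and has derivative $\rho_a$. So the sections have measure at most $4d/\ell$. The part where $|\sigma_a|\le d$ and $|\rho_a|\le d$ has measure at most $CAd^2$, and its sections are bounded.

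Each of these parts thus has norm at most $CA^{1/2}d$. Summing over dyadic $\ell$, we see that the part where $|\sigma_a|\le d$ has norm at most $CA^{1/2}d\log(2+1/d)$. Divide by $d$ and sum over dyadic $d$ from $\min(1,1/T)$ up to a constant. □

By (2.2b), the lemma applies to $\Omega=S^2$ with $A=C$. It shows that a product of two waves is integrable over a hyperplane, up to logarithms. The next result gains a power of $T$ when the rays of one of the waves are nearly parallel to the hyperplane.

PROPOSITION 3.2. *There are constants $c_0>0$ and $C_1$, depending only on the system, for which the following holds. Let $s=T^{-1/8}$ and $\Lambda\ge2+\log T$. Suppose that $\Lambda^{-1}\le|\xi|\le\Lambda$ and $|\sigma_{(i,\pm)}(\xi)|\le2s$, and put $e=\xi/|\xi|$. For modes $a=(j,\pm)$ and $b=(k,\pm)$, with any choices of the signs, define*
$$h_1=\frac{\mathbf 1_{|\sigma_a|\le s}\,\mathbf 1_{|\rho_a|\le s}}{|\sigma_a|+1/T},\qquad h_2=\frac{\mathbf 1_{|\sigma_b|\le s}}{|\sigma_b|+1/T}$$
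*for $(2\Lambda)^{-1}\le|\eta'|\le\Lambda$, and $h_1=h_2=0$ elsewhere. Then*
$$\int_{1/2}^{3/2}\!\!\int|N^i_{jk}(\eta,r\xi-\eta)|\,h_1(\eta)\,h_2(r\xi-\eta)\,d\eta\,dr\le C\Lambda^{C_1}s^{c_0}.\tag{3.9}$$

*Proof.* In this proof, $\lesssim$ allows a constant times a fixed power of $\Lambda$, and so it absorbs logarithms of $T$. Lemma 3.2 gives $\|h_1\|_e+\|h_2\|_e\lesssim1$. By (3.8b), the left side of (3.9) is $\lesssim1$.

We may therefore assume that $\Lambda^4s$ is small. Then $p_i(e)$ is small, so $|e'|$ is bounded below. Differentiating $p_j=\sigma_{(j,+)}\sigma_{(j,-)}$ in the direction $e$, we see that
$$|p_j(\eta)|+|p_j(e,\eta)|\lesssim s\quad\text{on the support of }h_1.\tag{3.10a}$$
Likewise, $|p_k|\lesssim s$ on the support of $h_2$, and $|p_i(r\xi)|\lesssim s$. Put $\beta=s^{1/10}$.

Suppose first that $\|\mathcal P_e\|\le\beta$. Lemma 2.2 then shows that the symbol is $\lesssim\beta^{c_1}$ throughout the integral, and (3.9) follows from (3.8b).

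Suppose next that $\|\mathcal P_e\|>\beta$. Now we bound the symbol by $C\Lambda^3$ and show that the integral $\int h_1^e(\eta)h_2^e(-\eta)\,d\eta$ is small. Let $\Delta_j,\Delta_k$ be the forms (2.3), with $e$ in place of $\xi$.

Let $q$ be a real polynomial of degree at most two, with leading coefficient $q_2$ and discriminant $4\Delta\ne0$. Then
$$\operatorname{meas}\{r:|q(r)|\le\mu\}\le C\mu|\Delta|^{-1/2}.$$
Indeed, if $|q_2|\mu\le|\Delta|/2$, this follows from the identity $(q')^2=4q_2q+4\Delta$. Otherwise it follows from the bound $C(\mu/|q_2|)^{1/2}$ for the same measure.

We have $h_1\lesssim(|p_j|+1/T)^{-1}$, and similarly for $h_2$. A sum over dyadic $\mu$ therefore gives
$$h_1^e(\eta)\lesssim|\Delta_j(\eta)|^{-1/2},\qquad h_2^e(-\eta)\lesssim|\Delta_k(\eta)|^{-1/2}.\tag{3.10b}$$

Each $\eta$ is congruent modulo $e$ to a unique covector $(\tau,y)$ with $y\cdot e'=0$. We use $(\tau,y)$ as coordinates on $e^\perp$. The distortion is bounded, since $|e'|$ is bounded below. We claim that
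$$|\mathcal P_e(y)|\le C|y|^2\big(|\Delta_j(\tau,y)|+|\Delta_k(\tau,y)|\big).\tag{3.10c}$$
By homogeneity, take $|y|=1$. For large $|\tau|$ we have $\Delta_j\ge1$. For bounded $\tau$, we use the fact that the resultant is a combination of $\Delta_j$ and $\Delta_k$ with polynomial coefficients. This proves the claim.

Let $J$ be the set of unit vectors $y\perp e'$ with $|\mathcal P_e(y)|\le\beta^2$. On this circle, $\mathcal P_e$ is a binary quartic whose maximum modulus exceeds $\beta$. Factoring it into four complex linear forms shows that $|J|\le C\beta^{1/4}$. We divide the integral into three parts.

*Where $y/|y|\in J$.* Apply Lemma 3.2 to $h_1$ with $A=C|J|$, as Lemma 2.1 permits. By the Cauchy–Schwarz inequality, this part is $\lesssim\beta^{1/8}$.

*Where $|\Delta_k|\ge s^{1/2}$.* Here $h_2^e(-\eta)\lesssim s^{-1/4}$ by (3.10b). Also $\int h_1^e=\int h_1\lesssim s$ by (2.2b). This part is $\lesssim s^{3/4}$.

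*The remainder.* By (3.10a), $|\Delta_j|\lesssim s$ on the support of $h_1^e$. So (3.10c) gives
$$\beta^2|y|^2\lesssim|\Delta_j|+|\Delta_k|\lesssim s^{1/2}.$$
Hence $|y|\le y_0$ with $y_0\lesssim s^{1/4}/\beta$. By (3.10b), the smaller of the two factors in the integrand is $\lesssim(\beta|y|)^{-1}$. Since $y$ is a two-dimensional variable, this part is
$$\lesssim\beta^{-1}\int_{|y|\le y_0}\frac{h_1+h_2}{|y|}\,d\eta\lesssim\beta^{-1}y_0\lesssim s^{1/20}.$$

The three parts together are $\lesssim s^{1/80}$. □

*Note.* This is the only place where (N) is used.

3.4. *The Fourier transform of the source.* The following estimate is the main step.

PROPOSITION 3.3. *If $\gamma$ is small enough, depending only on the system, then $\mathcal F\le C\varepsilon_1$.*

*Proof.* Fix $T$, a mode $(i,\pm)$, and $\xi\ne0$ with $|\sigma_{(i,\pm)}(\xi)|\le2s$, where $s=T^{-1/8}$. We must prove that
$$|\hat F^i_T(\xi)|\le C\varepsilon_1T^{-\gamma}W(\xi).\tag{3.11}$$
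Put
$$e=\xi/|\xi|,\qquad R=T^\delta,\qquad \Lambda=T^{8\gamma}.$$
Note that $R\le\Lambda\le1/s$. If $T$ is bounded, or if $|\xi|\ge R$, then (3.11) follows from (3.4c) with $l=0$ and the choice of $\kappa$. We therefore assume that $T$ is large and $|\xi|\le R$.

*Step 1: localization to a hyperplane.* Choose $\varphi\in C_0^\infty(-\frac12,\frac12)$ with integral one, whose moments of orders $1,\dots,\kappa-14$ vanish. Let $\psi=\hat\varphi$. By Taylor's formula and (3.4c), $\hat F_T^i(\xi)$ differs from
$$I=\int R\,\varphi(R(r-1))\,\hat F^i_T(r\xi)\,dr=\int e^{-\mathbf i\xi\cdot X}\,\psi(\xi\cdot X/R)\,F^i_T(X)\,dX\tag{3.12}$$
by at most
$$C\varepsilon_1R^{-(\kappa-13)}T^2\langle\xi\rangle^{-12}\le C\varepsilon_1T^{-1}W(\xi).$$
So it is enough to estimate $I$. Introduce the norm
$$\|v\|_*^2=\frac{|\xi|}R\int_{T/2\le t\le2T}|\psi(\xi\cdot X/R)|\,\big(|v|^2+|\nabla v|^2\big)\,dX.$$
By (3.8a), $\|v\|_*\le C\|\langle\eta\rangle\hat v\|_e$. Since $|\xi|\le R$, this norm is also bounded by the $L^2_tH^1_x$ norm over $T/2\le t\le2T$.

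*Step 2: bounds in this norm.* Let $G$ be the sum of the $F_{T'}$ over a range $T_1\le T'\le T_2$ with $T_2\le2T$. Since $s\le2(T')^{-1/8}$, the definition of $\mathcal F$ and (3.5a) give
$$|\hat K^\flat(\sigma_a)\hat G^a(\eta)|\le C\mathcal F\,T_1^{-\gamma}\,W(\eta)\,\frac{\mathbf 1_{|\sigma_a|\le s}}{|\sigma_a|+1/T}.\tag{3.13a}$$
By (3.4b) and (3.5a), for $T/2\le t\le2T$,
$$\|\mathcal K^\sharp G(t)\|_{H^1}\le C\varepsilon_1s^{-1}T^{-1+\theta},\qquad\text{and hence}\qquad \|\mathcal K^\sharp G\|_*\le C\varepsilon_1T^{-1/4}.\tag{3.13b}$$

Let $P=\phi(|D|/\Lambda)-\phi(\Lambda|D|)$. Apply Lemma 3.2 to (3.13a) on each dyadic shell $|\eta|\approx M$. Apart from the factor $C\mathcal FT_1^{-\gamma}$, the shell contributes at most $M^{1/4}\langle M\rangle^{-8}\log^2T$ to $\|\mathcal K^\flat G\|_*$. For $(1-P)\mathcal K^\flat G$, only the shells with $M\le C/\Lambda$ or $M\ge\Lambda/C$ occur. Together with (3.13b), this gives
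$$\|\mathcal KG\|_*\le C\mathcal M\,T_1^{-\gamma}\log^2T,\tag{3.14a}$$
$$\|(1-P)\mathcal KG\|_*+\|\mathcal KG-P\mathcal K^\flat G\|_*\le C\mathcal M\,T^{-2\gamma}\log^2T.\tag{3.14b}$$
These bounds remain true if a bounded multiplier in $x$ is inserted in each mode of (2.1a).

Taking $T_1=1$ and $T_2=2T$, we get $\|U\|_*\le C\mathcal M\log^2T$. By (3.2),
$$|I|\le C\mathcal M^2R\,|\xi|^{-1}\log^4T.$$
If $|\xi|\le1/\Lambda$, then $|\xi|^{-1}\le CT^{-2\gamma}W(\xi)$, and (3.11) follows. From now on we assume $1/\Lambda\le|\xi|\le R$.

The cubic terms of (3.2) carry an extra factor $\mathcal D/T$. It remains to estimate $\mathcal B(U,U)$, where
$$\mathcal B(v,w)=\int e^{-\mathbf i\xi\cdot X}\psi(\xi\cdot X/R)\,\chi_T\,N^i(v,w)\,dX,\qquad \chi_T=\chi(t/T)\phi_L.$$
This form is symmetric, and $|\mathcal B(v,w)|\le CR|\xi|^{-1}\|v\|_*\|w\|_*$. We call a term *acceptable* if it is bounded by
$$C\mathcal M^2R\,|\xi|^{-1}T^{-3\gamma/2}\log^4T.\tag{3.15}$$
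Since $|\xi|^{-1}\le CR^{11}W(\xi)$ and $R^{12}=T^{2\gamma/5}$, acceptable terms satisfy the bound in (3.11). The cubic terms are acceptable.

*Step 3: old and new waves.* For $T/2\le t\le2T$, write $U=U^{\rm o}+U^{\rm n}$, where
$$U^{\rm o}=\sum_{T'\le T^{3/4}}\mathcal KF_{T'},\qquad U^{\rm n}=\sum_{T^{3/4}<T'\le2T}\mathcal KF_{T'}.$$
With $V=U+U^{\rm n}$, we have
$$\mathcal B(U,U)=\mathcal B(U^{\rm n},U^{\rm n})+\mathcal B(U^{\rm o},V).$$
The first term is acceptable by (3.14a), with $T_1>T^{3/4}$. The term $\mathcal B((1-P)U^{\rm o},V)$ is acceptable by (3.14a) and (3.14b).

At these times $U^{\rm o}$ is a free wave. By (2.1b),
$$PU^{\rm o}=\sum_a\int e^{\mathbf i\eta^a\cdot X}\,\Pi_a(\eta')\,m_a(\eta')\,d\eta',\qquad m_a=P(\eta')\sum_{T'\le T^{3/4}}\hat F^a_{T'}(\eta^a).$$
Write $PU^{\rm o}=w+w'$, where $w$ is obtained by inserting the factor $\phi(\rho_a/s)$ in these integrals.

The wave $w'$ has had time to leave the hyperplane. To see this, note that
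$$e'\cdot\nabla_{\eta'}(\eta^a\cdot X)=e\cdot X-t\rho_a.$$
On the support of the amplitude of $w'$ we have $|\rho_a|\ge s/2$. So if $|e\cdot X|\le T^{1/2}$, this derivative has modulus at least $T^{7/8}/8$. For $l\ge2$, derivatives of the phase of order $l$ are $O(T\Lambda^{l-1})$.

The old sources are supported in $|X|\le CT^{3/4}$. Hence, by (3.4a), derivatives of order $l$ of the amplitude are $O(\varepsilon_1T^{2+3l/4})$, for every $l$. Each integration by parts in the direction $e'$ thus gains $T^{-1/8}$. It follows that
$$|w'|+|\nabla w'|\le C\mathcal MT^{-20}\quad\text{where}\quad|e\cdot X|\le T^{1/2}.$$

Where $|e\cdot X|\ge T^{1/2}$, we have $|\xi\cdot X|/R\ge T^{1/4}$, so $|\psi(\xi\cdot X/R)|\le CT^{-20}$. There we use the bound $|w'|+|\nabla w'|\le C\mathcal F$. Finally, $V$ is supported in $|x|\le CT$, and $|V|+|\nabla V|\le C\mathcal M$ by (3.6). So $\mathcal B(w',V)$ is acceptable.

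*Step 4: the grazing wave.* We have $V=\mathcal KG$, where $G$ is the sum of two sources of the kind considered in Step 2. Put $v=P\mathcal K^\flat G$. By (3.14a), with multipliers inserted, $\|w\|_*\le C\mathcal M\log^2T$. So $\mathcal B(w,V-v)$ is acceptable, by (3.14b).

The form $N^i$ contains no time derivatives of its arguments. As in (3.12), we therefore have
$$\mathcal B(w,v)=\int R\,\varphi(R(r-1))\,\big[N^i(\chi_Tw,v)\big]^\wedge(r\xi)\,dr.\tag{3.16}$$
Here
$$\widehat{\chi_Tw}=\sum_a\hat\chi_T(\sigma_a)\,\phi(\rho_a/s)\,\Pi_am_a,\qquad |\hat\chi_T(\sigma)|\le C_lT\langle T\sigma\rangle^{-l},$$
for every $l$ and uniformly in $L$. Since $Ts=T^{7/8}$, the region $|\sigma_a|>s$ contributes $O(\mathcal M^2T^{-10})$ to (3.16).

In the remaining region, the scalar coefficient of $\Pi_a$ in $\widehat{\chi_Tw}$ is at most $C\Lambda^2\mathcal Mh_1$, in the notation of Proposition 3.2. By (3.13a), the coefficient of $\Pi_b$ in $\hat v$ is at most $C\Lambda^2\mathcal Mh_2$.

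By (2.1a), the symbol of $N^i$ acting on the polarizations $\Pi_a(\eta')$ and $\Pi_b(\zeta')$ has modulus
$$\frac{|N^i_{jk}(\eta^a,\zeta^b)|}{4|B_j\eta'||B_k\zeta'|}\le C\Lambda^2\big(|N^i_{jk}(\eta,\zeta)|+\Lambda^2s\big).$$
Apply Proposition 3.2 to the first term on the right. Apply (3.8b) and Lemma 3.2 to the second. Taking $c_0\le1$, we obtain
$$|\mathcal B(w,v)|\le C\mathcal M^2\big(\Lambda^{C_2}s^{c_0}+T^{-10}\big),$$
where $C_2$ and $c_0$ do not depend on $\gamma$.

We now fix $\gamma$ so small that $8\gamma(C_2+1)\le c_0/8$. Then $\Lambda^{C_2}s^{c_0}\le\Lambda^{-1}=T^{-8\gamma}$. Since $R|\xi|^{-1}\ge1$, this last term is acceptable, and (3.11) is proved. □

3.5. *Energy estimates.* The sharp decay rate is available only for $\Gamma^{\le1}U$, so the commutators must be handled by interpolation. Because $S$ contains a time derivative, we interpolate in space-time.

PROPOSITION 3.4. *If $\mathcal M$ is small enough, then $\mathcal E\le C\varepsilon$.*

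*Proof.* Apply the operators $\nabla$ and $S+1$ repeatedly to (3.1), using $(S+1)\partial=\partial S$. For $|\alpha|\le\kappa$, this gives
$$(\partial_t+A^l\partial_l)\Gamma^\alpha U=\mathcal R_\alpha.$$
The term $\mathcal R_\alpha$ vanishes for $t\ge L$. With $Y=\Gamma^{\le1}U$, it is bounded by a sum of products of at least two factors $|\Gamma^{\alpha'}Y|$, of total order at most $\kappa-1$. The energy
$$E(t)=\sum_{|\alpha|\le\kappa}\int\langle A^0\Gamma^\alpha U,\Gamma^\alpha U\rangle\,dx$$
therefore satisfies
$$E'(t)\le C\mathcal D\,t^{-1}E+CE^{1/2}\sum_\alpha\|\mathcal R_\alpha\|_{L^2},\qquad 2\le t\le2L.\tag{3.17}$$

Let $dm=t^{-3-2\theta}dX$ on $t>0$, and let $Y_*=\chi_0\,\phi(t/2L)\,tY$. This function has compact support. It is bounded by $\mathcal D$, and it equals $tY$ for $2\le t\le L$.

For $0\le j\le m\le\kappa-1$ with $m\ge1$, put $n_j=\|\Gamma^{\le j}Y_*\|_{L^{2m/j}(dm)}$. Each field $\Gamma$ has constant divergence with respect to $dm$. So, for $p\ge2$, integration by parts gives
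$$\int|\Gamma z|^p\,dm\le C\int|z|\,|\Gamma z|^{p-2}\big(|\Gamma^2z|+|\Gamma z|\big)\,dm.$$
Hölder's inequality now yields $n_j^2\le Cn_{j-1}n_{j+1}$ for $0<j<m$. Consequently,
$$n_j\le Cn_0^{1-j/m}\,n_m^{j/m}.$$

By Hölder's inequality again, any product of at least two factors $|\Gamma^{\le j}Y_*|$, of total order at most $\kappa-1$, has norm at most $C\mathcal D\,\|\Gamma^{\le\kappa-1}Y_*\|_{L^2(dm)}$ in $L^2(dm)$. For $2\le t\le L$, the function $t^2|\mathcal R_\alpha|$ is bounded by a sum of such products. Thus
$$\int_2^{2L}t^{1-2\theta}\|\mathcal R_\alpha\|_{L^2}^2\,dt\le C\mathcal D^2(\varepsilon^2+\mathcal J),\qquad \mathcal J=\int_2^{2L}t^{-1-2\theta}E\,dt.\tag{3.18}$$

Multiply (3.17) by $t^{-2\theta}$, integrate, and use (3.18). For $2\le t_1\le2L$, we get
$$t_1^{-2\theta}E(t_1)+2\theta\int_2^{t_1}t^{-1-2\theta}E\,dt\le C\varepsilon^2+C\mathcal D\mathcal J.$$
If $C\mathcal D\le\theta$, the choice $t_1=2L$ shows that $\mathcal J\le C\varepsilon^2$. The proposition follows. □

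We can now finish the proof of Theorem 1.1. Propositions 3.1, 3.3, and 3.4 show that, whenever $\mathcal M$ is small,
$$\mathcal M\le C_*(\varepsilon+\mathcal M^2),\tag{3.19}$$
with $C_*$ independent of $L$.

Consider the set of $L\ge8$ for which the truncated problem has a global smooth solution with $\mathcal M\le2C_*\varepsilon$. For small $\varepsilon$, the local theory and (3.19) show that this set contains $L=8$. The norms (3.3) involve only the compact interval $[0,2L]$, so they depend continuously on $L$. By (3.19), the set is therefore open in $[8,\infty)$. It is closed, because the bounds for $\mathcal E$ and $\mathcal D$ pass to the limit and smoothness persists. So it contains every $L\ge8$.

For $t\le L/2$ the truncated solution solves (1.1a). Letting $L\to\infty$, we obtain the global solution and its first two bounds. We also obtain (3.11) for every $T$, with $C\varepsilon$ in place of $C\varepsilon_1$.

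Finally, define $\partial u_+$ as the sum over all $T$ of the free waves (2.1b) with $G=F_T$. Since $|\xi'|^{-5/4}\langle\xi'\rangle^{-10}$ belongs to $L^2(\mathbb R^3)$, the term with index $T$ has norm at most $C\varepsilon T^{-\gamma}$ in $L^2$.

At a time $t\ge2$, the terms with $T\le t/2$ agree with the corresponding terms of $\partial u=\sum_T\mathcal KF_T$. The terms $\mathcal KF_T(t)$ with $T>2t$ vanish. For the remaining values $t/2<T\le2t$, we use (3.13a), integrated in $\sigma_a$, together with (3.13b). This gives
$$\|\mathcal KF_T(t)\|_{L^2}\le C\varepsilon T^{-\gamma}\log(2T).$$
Hence $\|\partial u(t)-\partial u_+(t)\|_{L^2}\le C\varepsilon t^{-\gamma/2}$, and the theorem is proved. □
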